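\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\wsf}{w^{\mathrm{sf}}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Fl}{\operatorname{Fl}}
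\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hook}{\mathbin{\lrcorner}}

\title[Instanton corrections and SYZ fibrations]{On the Instanton Corrections of Ricci-Flat Metrics on Compact HyperK\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a compact hyperK\"ahler manifold with $b_2\geq 5$ and a holomorphic Lagrangian fibration, of any dimension and with arbitrary singular fibres. We construct a canonical wall-crossing structure on the base. We prove that, away from the singular fibres, every Ricci-flat K\"ahler metric with small fibres is obtained from the semi-flat metric by the Gaiotto--Moore--Neitzke iteration for this structure. Moreover, we compute the leading correction and show that the metrics determine the wall-crossing structure.
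\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry pairs Calabi--Yau manifolds so that counting holomorphic curves on one of them becomes a question about complex structures on the other. The geometric explanation of Strominger--Yau--Zaslow \cite{SYZ} makes three predictions. A degenerating Calabi--Yau manifold should be fibred by special Lagrangian tori. Dualizing the tori should produce the mirror. Finally, the Ricci-flat metric should be the semi-flat metric plus instanton corrections, indexed by discs that end on the tori.

For hyperK\"ahler manifolds the fibration comes from rotating a holomorphic Lagrangian fibration. Collins--Jacob--Lin \cite{CJL} constructed special Lagrangian fibrations on the complement of a plane cubic. Lau--Lee--Lin \cite{LLL} used the rotation to identify the complex affine structure of the base with the one that carries the scattering diagram of the Gross--Siebert program. On elliptic K3 surfaces, Lin \cite{Lin} proved that the disc counts obey the Kontsevich--Soibelman wall-crossing formula. As stressed in \cite{LLL}, the fibration, the discs and the metric all depend on one another, and the main obstacle is that the metric is not known. The third prediction is the subject of this paper.

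On the analytic side, the leading term is well understood. Gross--Wilson \cite{GW} approximated the metric of an elliptic K3 surface with $24$ nodal fibres up to an exponentially small error. Convergence to a semi-flat metric away from the singular fibres holds in all dimensions, by Gross--Tosatti--Zhang \cite{GTZ} and Hein--Tosatti \cite{HT}. Fu--Xiao--Yau \cite{FXY} recently expressed the metrics of Kummer surfaces through the Green operator of a glued background, and outlined the same for the Gross--Wilson metrics. These results do not organize the corrections by relative classes.

On the other hand, Gaiotto--Moore--Neitzke \cite{GMN} proposed an exact formula for hyperK\"ahler metrics on complex integrable systems. It is an integral equation whose input is a collection of numbers $a_\gamma(u)$, one for each point $u$ of the base and each relative class $\gamma$, subject to the wall-crossing formula. Such a collection is called a wall-crossing structure \cite{KS1}. Kachru--Tripathy--Zimet \cite{KTZ} applied the proposal to K3 surfaces on physical grounds. For compact manifolds it reads as follows.

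\begin{conj}\label{conj}
Let $\pi\colon X\to B$ be a holomorphic Lagrangian fibration of a compact hyperK\"ahler manifold. Then the smooth locus $B_0\subseteq B$ carries a wall-crossing structure, independent of the K\"ahler class, such that the Ricci-flat metrics with small fibres are given by the integral equation of \cite{GMN}.
\end{conj}

Rigorous work on this formalism, such as that of Garza \cite{Ga} and Fredrickson--Zimet \cite{FZ}, starts from given numbers $a_\gamma$ and from models of Ooguri--Vafa type near the singular fibres. For a general fibration neither the numbers nor the models are available. We prove the conjecture without any hypothesis on the singular fibres.

\begin{thm}[={\bf Theorem} \ref{main}]
Conjecture \ref{conj} holds whenever $b_2(X)\geq 5$. The numbers $a_\gamma(u)$ grow at most exponentially. For each compact $K\subseteq B_0$, every Ricci-flat K\"ahler metric with sufficiently small fibres is given over $K$ by the convergent iteration of \eqref{GMN}.
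\end{thm}

All known compact hyperK\"ahler manifolds have $b_2\geq 7$. Thus the theorem applies to every elliptic K3 surface and to every Lagrangian fibration of $K3^{[n]}$, generalized Kummer or O'Grady type. In the other direction, the metrics remember the numbers.

\begin{thm}[see {\bf Theorem} \ref{second}]
The wall-crossing structure is unique and non-zero. With the notation of Section \ref{sec:SYZ}, the Ricci-flat K\"ahler form satisfies
\[
\omega=\omega^{\mathrm{sf}}-\frac{i}{4\pi^3}\,\partial\bar\partial\sum_\gamma a_\gamma(u)K_0(2\pi R|Z_\gamma|)e^{2\pi i\gamma(\theta)}+O\big(R^Ce^{-4\pi R\mu(u)}\big)
\]
along a generic fibre $X_u$, where $\mu(u)$ is the least $|Z_\gamma(u)|$ with $a_\gamma(u)\neq0$.
\end{thm}

The $a_\gamma(u)$ arise here as complex Stokes constants. They are expected to be the virtual counts of holomorphic discs, and to agree with those of \cite{Lin} for K3 surfaces. We do not prove this, nor that they are rational.

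The idea is to let the Torelli theorem take the place of a model for the singular fibres. A member of the twistor family depends only on its periods. Differentiating this statement gives a flat partial connection over the space of all metrics and twistor parameters. Near a smooth fibre the connection is controlled by harmonic $2$-forms, whose $L^2$-norms are cohomological. Its flat sections are Darboux coordinates, and their transition maps are holomorphic and periodic in the periods. The Fourier coefficients of these maps are constants, and they produce the $a_\gamma$. The connection is a counterpart of the isomonodromy equations which are derived in \cite{GMN} from Ward identities of the gauge theory. The passage from transition maps to wall-crossing structures follows Kontsevich--Soibelman \cite{KS2}.

\subsection*{Outline of the paper}
Section \ref{sec:SYZ} collects the facts on Lagrangian fibrations that we use, and sets up the semi-flat coordinates and the integral equation. In Section \ref{sec:proof} we construct the connection, the Darboux coordinates and the wall-crossing structure, and then prove the main theorem. Section \ref{sec:corr} treats the leading correction and uniqueness. A uniform estimate for the collapsing metrics is deferred to Appendix \ref{app}.

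\section{SYZ Fibration on HyperK\"ahler Manifolds}\label{sec:SYZ}

Let $X$ be a simply connected compact K\"ahler manifold of dimension $2n$, with $\rH^{2,0}(X)$ spanned by a symplectic form $\Omega$ and with $b_2\geq5$. Write $M$ for the underlying smooth manifold and $q$ for the Beauville--Bogomolov--Fujiki form. Let $\pi\colon X\to B\subseteq\bP^k$ be a Lagrangian fibration with connected fibres onto a normal variety. Let $\chi$ be the Fubini--Study form and $\ell=[\pi^*\chi]\in \rH^2(X,\Z)$, so that $q(\ell)=0$. The fibres $X_u$ over the smooth locus $B_0$ are complex tori. We use the following known results.

\begin{thm}\label{facts}\hfill
\begin{enumerate}
\item \cite{Mat} The restriction $\rH^2(X,\R)\to \rH^2(X_u,\R)$ has kernel $\ell^\perp$. The map $\pi$ extends to a family of Lagrangian fibrations over the small deformations of $X$ on which $\ell$ has type $(1,1)$.
\item \cite{V2,SV} For every $s\in\C$, the form $\Omega+s\pi^*\chi$ is holomorphic symplectic for a complex structure on $M$ of K\"ahler type. The map $\pi$ stays holomorphic, and the complex structures of the base and of the fibres do not change.
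\item \cite{AV1,AV2} There is $N_0$ such that the K\"ahler cone of every deformation of $X$ is a component of the complement, in the positive cone, of hyperplanes $\delta^\perp$. Here the $\delta$ are certain integral $(1,1)$-classes with $-N_0\leq q(\delta)<0$.
\item \cite{V1,Mar} The monodromy group has finite index in $O(\rH^2(X,\Z))$. A parallel transport operator which preserves the Hodge structures and takes a K\"ahler class to a K\"ahler class is induced by an isomorphism.
\end{enumerate}
\end{thm}

Since $\rH^1(X,\C)=0$, the global invariant cycle theorem gives
\begin{equation}\label{noinv}
\rH^1(X_u,\C)^{\pi_1(B_0)}=0.
\end{equation}
By Theorem \ref{facts} (1), all K\"ahler classes restrict to multiples of one primitive polarization $E$ of $X_u$. We scale them so that they restrict to $E$. Let $\omega$ be the Ricci-flat form in such a class, and define $R>0$ by $2q(\omega)=R^2q(\Omega,\bar\Omega)$. The fibres are small compared with the base when $R$ is large. For $\zeta\in\C^*$, the form
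\begin{equation}\label{twistor}
\varpi(\zeta)=\omega+\frac{iR}{2}\big(\zeta^{-1}\Omega+\zeta\bar\Omega\big)
\end{equation}
is holomorphic symplectic for a complex structure $J_\zeta$ of the twistor family. For $|\zeta|=1$, the map $\pi$ is a special Lagrangian fibration of $(M,J_\zeta)$.

\subsection{The semi-flat coordinates}
We regard $E$ as a constant symplectic form on $\bT=\rH_1(X_u,\R)/\rH_1(X_u,\Z)$, and identify the Lie algebra of $\bT$ with $V=\rH^1(X_u,\R)$ by $z\mapsto E(z,\cdot)$. The mean value of a $1$-form $\lambda$ on $\bT$ is denoted by $\av\lambda\in V_\C$. A point $p\in X_u$ determines an affine parametrization $\iota\colon\bT\to X_u$ with $\iota(0)=p$.

Consider pairs $(\eta,\lambda)$, where $\eta$ is a closed $2$-form on $M$ and $\iota^*\eta+d\lambda=bE$ for a constant $b$. We take them modulo the pairs $(d\alpha,df-\iota^*\alpha)$ and the multiples of $(\pi^*\chi,0)$. The real pairs with $b=0$ form the space $\hV=\rH^2(X,X_u;\R)/\R\ell$, which fits into
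\[
0\to V\to \hV\to \ell^\perp/\ell\to0 .
\]
Those with $b=1$ form an affine space over $\hV$. It can also be defined by singular cochains, using a fixed integral cocycle in the class $E$. Hence it has an integral structure, which is respected by diffeomorphisms of $M$ and by isotopies of $\iota$. We work on the universal cover $\widetilde B_0$ and on the universal covers of the fibres. There we trivialize these spaces by parallel transport and choose an integral point as origin.

Let $\cA(\eta)$ be the class of the pair $(\eta,\lambda)$ with $\av\lambda=0$. Then $\cA(d\alpha)=\av\iota^*\alpha$. It follows that if $\eta$ varies with $b$ fixed, and $\iota$ moves with velocity $\xi$, then
\begin{equation}\label{variation}
\frac{d}{dt}\cA(\eta)=\cA(\dot\eta)+\av\iota^*(\xi\hook\eta).
\end{equation}
We define
\begin{equation}\label{sf}
Z=\cA(\Omega),\qquad\theta=\cA(\omega),\qquad \wsf=\cA(\varpi(\zeta))=\theta+\frac{iR}2\big(\zeta^{-1}Z+\zeta\bar Z\big).
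\end{equation}
The vector $Z\in\hV_\C$ depends only on $u$, and translating $p$ by $z$ adds $z$ to $\theta\in\hV$. For a fixed metric, $dZ$ and $d\theta$ take values in $V_\C$. By \eqref{variation},
\begin{equation}\label{dZ}
E(dZ(\xi),z)=\Omega(\xi,z)\quad\text{for vertical }z,
\end{equation}
so $dZ$ identifies $T_uB$ with the Lagrangian subspace $\rH^{1,0}(X_u)\subseteq V_\C$. The components of
\[
h_\vartheta=\re(e^{-i\vartheta}Z)
\]
are the complex affine coordinates of the special Lagrangian fibration at $\zeta=e^{i\vartheta}$.

\subsection{Wall-crossing structures and the integral equation}
A \emph{charge} is a class $\gamma\in\rH_2(X,X_u;\Q)$ with $\int_\gamma\pi^*\chi=0$. It defines the linear form $\int_\gamma\eta+\int_{\partial\gamma}\lambda$ on $\hV$. Thus $Z_\gamma:=\gamma(Z)=\int_\gamma\Omega$, and $\gamma(z)=E(z,\partial\gamma)$ for $z\in V$. Put $\langle\gamma,\gamma'\rangle=E(\partial\gamma,\partial\gamma')$ and fix a norm on charges. The vector fields
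\[
e_\gamma=\frac{i}{2\pi}\,e^{2\pi i\gamma(w)}\,\partial\gamma,\qquad w\in\hV_\C,
\]
span the usual Lie algebra of wall-crossing, since $e_{\gamma'}$ sends $e^{2\pi i\gamma(w)}$ to $\langle\gamma,\gamma'\rangle e^{2\pi i(\gamma+\gamma')(w)}$. We call $u$ \emph{generic} if $\langle\gamma,\gamma'\rangle=0$ whenever $Z_\gamma(u)/Z_{\gamma'}(u)>0$. By \eqref{dZ}, this excludes only countably many real hypersurfaces.

\begin{definition}[cf.~\cite{KS1,KS2}]\label{WCS}
Let $\Gamma$ be a lattice of charges. A wall-crossing structure is a collection of numbers $a_\gamma(u)\in\C$, for $u\in\widetilde B_0$ and $\gamma\in\Gamma$ with $\partial\gamma\neq0$, with the following properties.
\begin{enumerate}
\item[(W1)] If $a_\gamma(u)\neq0$ then $|Z_\gamma(u)|\geq c\|\gamma\|$, with $c>0$ locally uniform in $u$.
\item[(W2)] For an arc $J$ of length less than $\pi$, let $S_J(u)$ be the formal composite of the time-one flows
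\[
\exp\Big(\sum_{\arg Z_\gamma(u)=\vartheta}a_\gamma(u)e_\gamma\Big),\qquad\vartheta\in J,
\]
applied in order of increasing $\vartheta$. If no $\arg Z_\gamma(u_0)$ is an endpoint of $J$, then each Fourier coefficient of $S_J(u)$ is constant near $u_0$.
\end{enumerate}
It is exponentially bounded if $|a_\gamma(u)|\leq e^{C\|\gamma\|}$ for generic $u$, with $C$ locally uniform.
\end{definition}

Fix a generic $u$, and let $p$ lie over a point near $u$. Let $\partial\gamma=\gamma^{1,0}+\gamma^{0,1}$ be the Hodge decomposition in $V_\C=\rH^1(X_{\pi(p)},\C)$. The integral equation is
\begin{equation}\label{GMN}
w(\zeta)=\wsf(p,\zeta)+\frac1{4\pi^2}\sum_\gamma a_\gamma(u)\int_{\R_+Z_\gamma(u)}\frac{\zeta'\gamma^{1,0}+\zeta\gamma^{0,1}}{\zeta'-\zeta}\,e^{2\pi i\gamma(w(\zeta'))}\,\frac{d\zeta'}{\zeta'} .
\end{equation}
When $\zeta$ lies on a contour, we take the boundary value from the counter-clockwise side.

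\begin{rmk}
The kernel equals $\frac12\frac{\zeta'+\zeta}{\zeta'-\zeta}\partial\gamma+\frac12(\gamma^{1,0}-\gamma^{0,1})$. The second term is independent of $\zeta$. Absorbing its contribution into $\theta$ turns \eqref{GMN} into the equation of \cite{GMN} for $\cX_\gamma=e^{2\pi i\gamma(w)}$, with the logarithms expanded. We keep this term because it gives the metric on $X$ itself, with no reparametrization of the fibres.
\end{rmk}

Let $\cH$ be the Banach space of bounded maps $\C^*\to V_\C$ which are $\frac12$-H\"older in $\log|\zeta|$ along each ray, uniformly in the ray. Below, $c$ and $C$ are positive constants that may change from line to line.

\begin{lem}\label{contraction}
Let $a$ be an exponentially bounded wall-crossing structure, and let $u$ be a generic point of a fixed compact set. If $\pi(p)$ is close to $u$ and $R$ is large, then \eqref{GMN} is the fixed point equation of a contraction, for $y=w-\wsf$ in the unit ball of $\cH$. The solution is smooth in $p$, and $y$ and each of its derivatives in $p$ are $O(e^{-cR})$.
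\end{lem}
\begin{proof}
By (W1), on the contour of $\gamma$ we have
\[
|e^{2\pi i\gamma(\wsf)}|\leq\exp\Big(-\frac\pi2R|Z_\gamma(u)|\big(|\zeta'|+|\zeta'|^{-1}\big)\Big).
\]
The H\"older norm of $e^{2\pi i\gamma(y)}$ is at most $e^{C\|\gamma\|}$. So $a_\gamma e^{2\pi i\gamma(w)}$ has norm at most $e^{(C-cR)\|\gamma\|}$ in $L^1\cap C^{1/2}$, as a function of $\log|\zeta'|$. By the Plemelj--Privalov theorem, the integral maps this space to $\cH$ with norm $O(\|\gamma\|)$. A derivative in $y$ or in $p$ costs a power of $R\|\gamma\|$. Summing over the lattice proves the lemma.
\end{proof}

\section{Equivalence of the Two Metrics}\label{sec:proof}

\subsection{The space of collapsing metrics}
We need all the deformations of the fibration at once. In this section $R$ is absorbed into $\Omega$ and $Z$, so the large parameter is $|Z|$.

\medskip
\paragraph{\bf (A) Parameters}
Let $\cD$ be a small connected conical neighbourhood of $[\Omega]$ in the quadric $\{q=0\}\subseteq(\ell^\perp/\ell)_\C$. Theorem \ref{facts} (1) and the local Torelli theorem give a smooth family of fibrations $(M,\Omega_d,\pi_d)$, for $d\in\cD$, with $[\Omega_d]\equiv d$ modulo $\ell$. We may take $\Omega_{td}=t\Omega_d$ and $\pi_{td}=\pi_d$ for $t>0$. Let $\cD^\circ$ be the complement of the hyperplanes $\delta^\perp$, for all integral $\delta\in\ell^\perp/\ell$ with $-N_0\leq q(\delta)<0$. These hyperplanes are locally finite, because $\ell^\perp/\ell$ has signature $(2,b_2-4)$.

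Let $\beta\in\rH^2(M,\R)/\R\ell$ restrict to $E$. There is a unique $s\in\C$ with $q(\Omega_d+s\ell,\beta)=0$, and a unique lift $x$ of $\beta$ with $2q(x)=q(d,\bar d)$.

\begin{lem}\label{kahler}
There is $q_0$ such that, for all $d\in\cD^\circ$ and $s\in\C$, every real $(1,1)$-class $x$ on $(M,\Omega_d+s\pi_d^*\chi)$ which restricts to $E$ and has $q(x)>q_0$ is K\"ahler.
\end{lem}
\begin{proof}
The number $q(x,\ell)$ is a positive constant. These classes form a convex set. It contains the sum of a K\"ahler class and a large multiple of $\ell$, which is K\"ahler. If one of them lies on a wall $\delta^\perp$, the Hodge index theorem gives $q(\delta,\ell)^2\leq N_0\,q(x,\ell)^2/q(x)$. For large $q_0$ this forces $q(\delta,\ell)=0$, which is excluded by $d\in\cD^\circ$.
\end{proof}

So for $d\in\cD^\circ$ large, each pair $(d,\beta)$ gives a hyperK\"ahler structure on $M$, which we again denote by $(\Omega,\omega)$. Fix $u_0\in\widetilde B_0$. Let $\cB$ be the set of pairs consisting of $d\in\cD$ and a fibre of $\pi_d$ near $X_{u_0}$. By \eqref{dZ}, $Z$ embeds $\cB$ as a cone in $\hV_\C$. Each map $h_\vartheta\colon\cB\to\hV$ is a submersion. Indeed, the real part maps $\rH^{1,0}$ onto $V$, and it maps $T_d\cD=d^\perp$ onto $\ell^\perp/\ell$.

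Let $\cB^\circ$ be the part of $\cB$ over $\cD^\circ$ where $|Z|$ is large. Giving $\theta\in\hV$ is the same as giving $\beta$ and a point of the universal cover of the fibre. Thus
\[
\cM=\cB^\circ\times\hV
\]
parametrizes triples $(\Omega,\omega,\iota)$, with coordinates $(Z,\theta)$.

\medskip
\paragraph{\bf (B) Periodicity}
\begin{prop}\label{periodic}
There is a rational lattice $L\subseteq\hV$ of full rank, independent of $u_0$, such that the triples at $(Z,\theta)$ and $(Z,\theta+\lambda)$ are isomorphic for all $\lambda\in L$.
\end{prop}
\begin{proof}
Fix $d$. The smooth locus of the base has the Hodge metric, given by $T_uB\cong\rH^{1,0}$, and the lattice of $1$-forms $dZ_\gamma$ with $\partial\gamma$ integral. Neither depends on $s$. Let $\mathrm{Aut}_d$ be the group of biholomorphisms preserving both. We claim that it is finite.

The Hodge volume form is a multiple of the push-forward of $(\Omega\wedge\bar\Omega)^n$, so the volume is finite. A closed group of isometries acts properly, hence $\mathrm{Aut}_d$ is compact. Now let $g\in\mathrm{Aut}_d$ be $C^1$-close to the identity on a neighbourhood of finitely many loops which generate the monodromy. Then $g$ fixes the forms $dZ_\gamma$ there, so $Z(gu)-Z(u)$ is a flat section of $V_\C$. It vanishes by \eqref{noinv}, and $g=\id$. This proves the claim.

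For an integral $\lambda\in\ell^\perp$, consider the transvection
\[
t_\lambda(x)=x+q(x,\ell)\lambda-q(x,\lambda)\ell-\tfrac12q(\lambda)q(x,\ell)\ell .
\]
After replacing $\lambda$ by a multiple, $t_\lambda$ is a monodromy operator. It takes the classes of $(\Omega,\omega)$ at $(d,\beta)$ to those at $(d,\beta+\lambda')$, where $\lambda'=q(\beta,\ell)\lambda$ is a constant vector. By Theorem \ref{facts} (4), it is induced by an isomorphism $f$ of hyperK\"ahler structures. Such isomorphisms deform uniquely with $(d,\beta)$ by the local Torelli theorem, and being isometries they have limits. So they form a finite covering of the connected space of pairs $(d,\beta)$.

Each $f$ preserves $\ell$, so it induces an element of $\mathrm{Aut}_d$. This element is constant as $\beta$ varies. By composing several such isomorphisms, and so replacing $\lambda$ by another multiple, we make it trivial for one value of $d$. Triviality is a closed condition on the covering. It is open by the flat section argument above. Hence for every $(d,\beta)$ we obtain an $f$ which acts trivially on the base, and therefore on $V$.

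Such an $f$ acts on $\theta$ by an integral affine map. The linear part is the identity on $V$ and on $\ell^\perp/\ell$. So it differs from the identity by a monodromy invariant element of $\mathrm{Hom}(\ell^\perp/\ell,V)$, which is zero by \eqref{noinv}. Thus $f$ fixes $Z$ and translates $\theta$ by an integral lift of $\lambda'$. By continuity, the same lift occurs for all parameters and all fibres. Let $L$ be generated by $\rH_1(\bT,\Z)$ and these lifts, as $\lambda$ runs through a rational basis of $\ell^\perp/\ell$.
\end{proof}

We let $\Gamma$ be the lattice of charges dual to $L$.

\medskip
\paragraph{\bf (C) Estimates}
A family of functions on $\bT$, indexed by points of $\cM$, is called \emph{moderate} if the functions extend holomorphically to $|\im z|<c|Z|$ and are bounded there by $|Z|^C$. Expanding in Fourier series, we see that
\begin{equation}\label{moderate}
\text{a moderate function differs from its mean by }O(e^{-c|Z|})\text{ on a strip }|\im z|<c|Z|.
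\end{equation}
A local holomorphic section and the flat structure of the fibres give coordinates $(u,z)$ near a smooth fibre. In these coordinates the complex structure is invariant under translations of $z$. A tensor along the fibre is called moderate if its components are. By Proposition \ref{periodic}, it is enough to consider $\theta$ in a bounded set. The complex structures then lie in a compact family, and we choose the sections in finitely many smooth families.

\begin{prop}\label{apriori}
Let $K\subseteq B_0$ be compact, and let $\cD$ be small enough. Along the fibres over $K$, every harmonic $2$-form whose class is bounded by a fixed power of $|Z|$ is moderate. In particular, $\omega$ and $\Omega$ are moderate.
\end{prop}

The proof is given in Appendix \ref{app}. The estimate is uniform up to the hyperplanes removed from $\cD$.

\subsection{The isomonodromy connection}
\begin{lem}\label{velocity}
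Given a tangent vector $(\dot Z,\dot\theta)$ of $\cM$, there is a unique first order trivialization of the family in which $\dot\omega$ and $\dot\Omega$ are harmonic. Let $\xi$ be the velocity of $\iota$ in this trivialization. Then $\xi$ is moderate if $|\dot Z|+|\dot\theta|\leq1$, and $\xi=0$ for the Euler vector $(Z,0)$.
\end{lem}
\begin{proof}
Rescaling or rotating the three K\"ahler forms has harmonic derivatives. So does varying the class of one of them by a primitive $(1,1)$-class, with the other two forms fixed, since the derivative is then a closed primitive $(1,1)$-form. These deformations span all first order variations of three orthogonal classes of equal square. A first order deformation which fixes the three classes is a Lie derivative, by the local Torelli theorem and the linearized Calabi uniqueness theorem. This proves existence. Uniqueness holds because there are no Killing fields.

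If we fix the complex structure and $\iota$, and add a multiple of $\ell$ to $[\omega]$, then $\dot\omega=b\pi^*\chi+dd^cf$ has constant trace and is harmonic. Also $\dot\Omega$ is a real multiple of $\Omega$, and $\dot\theta=\av\iota^*d^cf=0$. This is the Euler direction, and $\xi=0$.

Now let $|\dot Z|+|\dot\theta|\leq1$. The classes of $\dot\omega$ and $\dot\Omega$ are polynomially bounded. By Proposition \ref{apriori} these forms are moderate, and so is the variation $\dot I$ of the complex structure. We have $I\circ d\iota=d\iota\circ j$ for a constant complex structure $j$ on $\bT$. In the coordinates $(u,z)$, the derivative of this equation is
\[
I\circ d\xi-d\xi\circ j+(\partial_\xi I)\circ d\iota=d\iota\circ\frac{dj}{dt}-\dot I\circ d\iota .
\]
The left side has constant coefficients on $\bT$. It is triangular with respect to the base and fibre components of $\xi$, with the flat Cauchy--Riemann operator on the diagonal. So it has a uniformly bounded left inverse on each non-zero Fourier mode. The first term on the right is constant. Hence $\xi$ minus its mean is moderate.

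It remains to bound the mean. By \eqref{noinv}, $\rH_1(X_u,\Q)$ is spanned by the boundaries of finitely many cylinders lying over loops in $B_0$. These cylinders are charges. Choose $K$ to contain the loops. Then the values of $\cA(\dot\Omega)$ and $\cA(\dot\omega)$ on the cylinders are polynomially bounded. By \eqref{variation}, so are $\av\iota^*(\xi\hook\Omega)$ and $\av\iota^*(\xi\hook\omega)$. The first controls the base component of the mean of $\xi$. The second then controls the fibre component, since $\iota^*\omega$ has mean $E$.
\end{proof}

Let $\cF$ be the kernel of $d\wsf$ in the complexified tangent bundle of $\cM\times\C^*$. For $D\in\cF$ let $\xi_D$ be the velocity of Lemma \ref{velocity}, extended complex linearly. Define a complex vector field $Y_D$ on $\bT$ by
\begin{equation}\label{Y}
Y_D\hook\iota^*\omega=\iota^*\big(\xi_D\hook\varpi(\zeta)\big).
\end{equation}
The $1$-form $Y$ along $\cF$ is $L$-periodic, and it depends on $\theta$ and $z$ only through $\theta+z$. Let $|D|$ be the norm of the $\cM$-component of $D$, modulo the Euler vector.

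\begin{prop}\label{connection}
The partial connection $D\mapsto D-Y_D$ is flat. It preserves $\iota^*\omega$, and $\av(Y_D\hook\iota^*\omega)=0$. On any fixed strip in $z$, for $|Z|$ large,
\begin{equation}\label{Ybound}
|Y_D|\leq Ce^{-c|Z|}\big(|\zeta|+|\zeta|^{-1}\big)|D| .
\end{equation}
\end{prop}
\begin{proof}
Write $\varpi=\varpi(\zeta)$. Since $D\wsf=0$, the class $D[\varpi]$ is a multiple of $\ell$. It is orthogonal to $[\varpi]$, because $q(\varpi)=0$. As $q(\varpi,\ell)\neq0$, it vanishes. Let $\widetilde D$ be the lift of $D$ to $M\times\cM\times\C^*$ given by Lemma \ref{velocity}. The derivative of $\varpi$ along $\widetilde D$ is harmonic and exact, so it is zero.

Now \eqref{variation} says that the right side of \eqref{Y} has mean zero. Lemma \ref{velocity} and \eqref{moderate} bound it by the right side of \eqref{Ybound}. They also give $\iota^*\omega=E+O(e^{-c|Z|})$, and \eqref{Ybound} follows. Since $\iota^*\varpi=\iota^*\omega$, we have $D(\iota^*\omega)=d\iota^*(\xi_D\hook\varpi)=\mathcal L_{Y_D}\iota^*\omega$.

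If a complex vector field $v$ on $M$ preserves $\varpi$, then $v\hook\varpi$ is a holomorphic $1$-form for $J_\zeta$, hence zero. So $v$ has type $(0,1)$. Apply this to $[\widetilde D,\widetilde D']-\widetilde{[D,D']}$. It shows that the lifts $\widetilde D$ and the vertical $(0,1)$-vectors span an involutive distribution. The torus $\iota(\bT)$ is totally real for $J_\zeta$, because $\iota^*\varpi$ is non-degenerate. Thus \eqref{Y} says that $\xi_D-d\iota(Y_D)$ has type $(0,1)$. The vectors $D-Y_D$ therefore span the preimage of that distribution under $\iota$. The preimage is involutive, which is the flatness.
\end{proof}

\subsection{Darboux coordinates}
A \emph{neighbourhood} of $(Z_0,\vartheta_0)\in\cB\times S^1$ will mean the set of $(Z,\theta,\zeta)\in\cM\times\C^*$ with $|Z|$ large, $Z/|Z|$ close to $Z_0/|Z_0|$ and $\arg\zeta$ close to $\vartheta_0$. We allow $Z_0\notin\cB^\circ$. A function on such a set is regarded as a function of $z$ as well, by evaluating it at $\theta+z$.

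For a map $f=\id+y$ with $y\colon\bT\to V_\C$, define the flux
\[
\Fl(f)=\av\big(E(y,dz)+\tfrac12E(y,dy)\big).
\]
Integration by parts shows that its first variation is
\begin{equation}\label{flux}
\delta\Fl(f)=\av E(\delta f,df).
\end{equation}

\begin{definition}\label{admissible}
An admissible coordinate at $(Z_0,\vartheta_0)$ is a smooth function $w=\wsf+y$ on a neighbourhood, such that
\begin{enumerate}
\item[(a)] $y$ is $L$-periodic with values in $V_\C$, extends holomorphically to a fixed strip in $z$, and is $O(e^{-c|Z|})$ there, uniformly in $\zeta$;
\item[(b)] $(D-Y_D)w=0$ for all $D\in\cF$;
\item[(c)] on each torus, $f=\id+y$ satisfies $f^*E=\iota^*\omega$ and $\Fl(f)=0$.
\end{enumerate}
\end{definition}

Fix the hyperK\"ahler structure and let only $p$ and $\zeta$ vary. The vector $\partial_{\bar\zeta}$ lies in $\cF$ and has $Y=0$. As $D$ runs over the vectors of $\cF$ that move only $p$, the vectors $D-Y_D$ span the $(0,1)$-space of $J_\zeta$. So an admissible coordinate is holomorphic in $\zeta$ and $J_\zeta$-holomorphic in $p$. A $(2,0)$-form is determined by its restrictions to the totally real tori. Hence (c) gives
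\begin{equation}\label{darboux}
\varpi(\zeta)=w(\cdot,\zeta)^*E .
\end{equation}

On $|\zeta|=1$ we have $\wsf=\theta+ih_\vartheta$. Since $h_\vartheta$ is a submersion, we can complete $\wsf$ to a coordinate system on $|\zeta|=1$ by real functions $\sigma_k$ of $(Z/|Z|,\vartheta)$, which range over a box. The vectors of $\cF$ tangent to $|\zeta|=1$ are spanned by the $\partial/\partial\overline{\wsf}$ and the $\partial/\partial\sigma_k$. We write $\bd=\bar\partial+d_\sigma$ for the differential along them. The set removed from $\cB$ has real codimension two. So by a cut-off argument, an equation $\bd\alpha=\alpha'$ between bounded forms extends across it in the sense of distributions.

\begin{lem}\label{fourier}
Let $F=O(e^{-c|Z|})$ be an $L$-periodic function on the part $|\zeta|=1$ of a neighbourhood of $(Z_0,\vartheta_0)$, with $\bd F=0$. Then $F=\sum F_\gamma e^{2\pi i\gamma(\wsf)}$ on a smaller neighbourhood, where $|F_\gamma|\leq e^{C\|\gamma\|}$ and the sum is over $\gamma\in\Gamma$ with $\gamma(h_{\vartheta_0}(Z_0))\geq c\|\gamma\|>0$.
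\end{lem}
\begin{proof}
The function $F$ is a periodic holomorphic function of $\wsf$, on a tube over a truncated open cone around $h_{\vartheta_0}(Z_0)$. So $|F_\gamma|\leq Ce^{2\pi\gamma(h)-c|h|}$ for every $h$ in the truncated cone. Fixing $h$ gives the bound. Letting $h\to\infty$ shows that $F_\gamma=0$ unless $\gamma$ is positive on the cone.
\end{proof}

\begin{prop}\label{existence}
Admissible coordinates exist at every $(Z_0,\vartheta_0)\in\cB\times S^1$.
\end{prop}
\begin{proof}
We first work on $|\zeta|=1$, with a Newton iteration in the manner of Webster \cite{We}.

\emph{Step 1. A homotopy operator.} Choose charges $\gamma_k\in\Gamma$, forming a rational basis, such that $\{\gamma_k>0\text{ for all }k\}$ is a narrow cone containing $h_{\vartheta_0}(Z_0)$. Put $x_k=\gamma_k(\wsf)$. We work on the product of the half-planes $\im x_k>T$ with the box. All functions are periodic in each $x_k$, with some period $\nu$. We use the sup norm with weight $\exp(\epsilon\sum\im x_k)$, for a small $\epsilon<2\pi/\nu$.

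Convolution with $\nu^{-1}(\cot(\pi x/\nu)+i)$ inverts $\partial_{\bar x}$ on the cylinder. Denote it by $\mathcal C$. The kernel is locally integrable, bounded as $\im x\to-\infty$, and $O(e^{-2\pi\im x/\nu})$ as $\im x\to+\infty$. So $\mathcal C$ is bounded for the weighted norm. Let $\phi(\im x)$ vanish below $T$ and equal $1$ above $T+\rho$. Put
\[
P_k(F\,d\bar x_k)=\mathcal C(\phi F),\qquad Q_kF=\mathcal C(F\,\partial_{\bar x_k}\phi).
\]
For a real variable, let $Q_k$ be the average against a bump function and let $P_k$ be the primitive with average zero. In each variable, $P_k$ is then a homotopy between the restriction to the smaller domain and $Q_k$, where $Q_k$ is zero on $1$-forms. Thus $P=\sum_kQ_1\cdots Q_{k-1}P_k$ satisfies $\bd P+P\bd=\id$ in positive degrees. Its norm is at most $C\rho^{-C}$ when the domain is shrunk by $\rho$. It commutes with translations of $\theta$.

\emph{Step 2. The iteration.} Flatness reads $\bd Y=\frac12[Y,Y]$. By \eqref{Ybound}, the norm of $Y$ on $|\im z|<2$ is as small as we wish when $\epsilon$ is small and $T$ is large. Put $y=PY$ and take $z+y$ as a new fibre coordinate. The connection becomes $\bd-Y'$, where
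\[
Y'\circ(\id+y)=Y+Yy-\bd y=Yy+\tfrac12P[Y,Y].
\]
Here $Yy$ is the derivative of $y$ along $Y$. The form $Y'$ is again flat. Indeed, by mollification the Leibniz and chain rules hold for bounded forms which are holomorphic in $z$ and have bounded $\bd$. Cauchy's estimates give $\|Y'\|\leq C\rho^{-C}\|Y\|^2$, after shrinking the domain and the strip by $\rho$.

Repeat this with $\rho=2^{-j}\rho_0$ at the $j$-th step. The coordinate changes converge to a map $f=\id+y$, with $y=O(e^{-c|Z|})$ and $(\bd-Y)f=0$. This system is elliptic, so $f$ is smooth over $\cB^\circ$. Every step preserves the periodicity and the dependence on $\theta+z$. Thus $w=\wsf+y$ satisfies (a) and (b) on $|\zeta|=1$.

\emph{Step 3. Normalization.} The connection preserves $\iota^*\omega$, so $f_*\iota^*\omega-E$ is annihilated by $\bd$. By Lemma \ref{fourier}, its coefficients are exponentially small holomorphic functions of $w$. It is exact on each torus. So it has a holomorphic primitive of the same kind along $V_\C$, found term by term. Moser's argument gives a periodic holomorphic map $g$, exponentially close to the identity, with $g^*E=f_*\iota^*\omega$. Replacing $w$ by $g(w)$, we obtain $f^*E=\iota^*\omega$. Then \eqref{flux} and Proposition \ref{connection} give
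\[
D\Fl(f)=\av(Y_D\hook f^*E)=0 .
\]
The flux is constant on each torus. Subtracting it from $y$ therefore preserves (a) and (b), and yields (c).

\emph{Step 4. All values of $|\zeta|$.} For $\zeta=e^{t+i\vartheta}$ we have
\[
\wsf=\theta+\sinh t\,\im(e^{-i\vartheta}Z)+i\cosh t\,\re(e^{-i\vartheta}Z).
\]
So $\wsf$ is constant along the paths
\[
Z(t)=Z_*/\cosh t,\qquad\theta(t)=\theta_*-\tanh t\,\im(e^{-i\vartheta}Z_*).
\]
They stay over $\cB^\circ$ and join each point of the neighbourhood to $|\zeta|=1$. Their velocity $D$ satisfies $|D|\leq C|Z(t)|/\cosh t$, because $Z$ moves in the Euler direction. This cancels the factor $|\zeta|+|\zeta|^{-1}$ in \eqref{Ybound}, so $|Y_D|\leq Ce^{-c|Z(t)|}$. For $t'$ between $0$ and $t$ we have $|Z(t')|\geq|Z(t)|\cosh(t-t')$. Hence the flow of $Y_D$ between $0$ and $t$ moves $z$ by $O(e^{-c|Z(t)|})$, uniformly in $t$. We extend $f$ by parallel transport along these paths. Then (a) holds by this estimate, (b) by flatness, and (c) by Proposition \ref{connection} and \eqref{flux}.
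\end{proof}

\subsection{The Stokes factors}
Fix $Z\in\cB$ and an arc $J$ of length less than $\pi$. Let $G(J)$ be the set of maps
\[
w\mapsto w+\sum_{\gamma\in\Gamma} y_\gamma e^{2\pi i\gamma(w)},\qquad y_\gamma\in V_\C,\quad |y_\gamma|\leq e^{C\|\gamma\|},
\]
which involve only charges with $\arg Z_\gamma\in J$ and $|Z_\gamma|\geq c\|\gamma\|>0$, and which are formally of the form $\exp\sum c_\gamma e_\gamma$. Here $c$ and $C$ may depend on the map. Let $G_\vartheta$ be the union of the $G(J)$ over closed arcs $J\subseteq(\vartheta-\frac\pi2,\vartheta+\frac\pi2)$.

\begin{lem}\label{transition}
If $w$ is an admissible coordinate at $(Z,\vartheta)$, then the others are exactly the $g(w)$ with $g\in G_\vartheta$.
\end{lem}
\begin{proof}
Let $w'$ be another one. The map $f'\circ f^{-1}-\id$ is annihilated by $\bd$ and depends on $\theta,z$ through $\theta+z$. By Lemma \ref{fourier}, $w'=g(w)$ for a series $g$ with the required support and bounds. This identity extends from $|\zeta|=1$ by parallel transport. The map $g$ preserves $E$, so formally
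\[
\log g=\sum_{\partial\gamma\neq0}c_\gamma e_\gamma+\sum_{\partial\gamma=0}v_\gamma e^{2\pi i\gamma(w)},\qquad v_\gamma\in V_\C .
\]
By \eqref{flux}, the second sum equals $\Fl(g)$. Also by \eqref{flux}, $\Fl(g\circ f)-\Fl(f)$ does not change as $f$ is deformed to the identity. So $\Fl(g)=\Fl(f')-\Fl(f)=0$. The same formulas prove the converse.
\end{proof}

The next two statements are versions of results of Kontsevich--Soibelman \cite{KS2}. We include proofs, since we need uniform bounds.

\begin{lem}\label{factor}
$G(J)$ is a group. If $J$ is the disjoint union of two arcs $J_1,J_2$, in either order, then each $g\in G(J)$ is uniquely $g_1g_2$ with $g_k\in G(J_k)$. The constants of products, inverses and factors depend only on those of the given maps, on $|Z|$ and on the length of $J$.
\end{lem}
\begin{proof}
Let $h=h_\vartheta$, where $\vartheta$ is the midpoint of $J$. The charges lie in a convex cone $\gamma(h)\geq c\|\gamma\|$. The formal statements follow by induction on $\gamma(h)$. For the bounds, we use the Banach algebra norm $\|y\|_t=\sum|y_\gamma|e^{-t\gamma(h)}$. If $g$ has coefficients $g_\gamma$, then
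\[
g\circ(\id+y)=\id+y+F(y),\qquad F(y)=\sum g_\gamma e^{2\pi i\gamma(w)}e^{2\pi i\gamma(y)} .
\]
For large $t$, the map $F$ is a contraction of the unit ball. This bounds products. If $g=g_1g_2$ and $g_2^{-1}=\id+y$, then $y=-\Pi F(y)$, where $\Pi$ keeps the charges with argument in $J_2$. This equation has a unique formal solution, and it has a solution in the unit ball. So $g_2^{-1}$ and $g_1=gg_2^{-1}$ are bounded. The case $J_1=\emptyset$ bounds inverses, and hence $g_2$.
\end{proof}

\begin{prop}\label{stokes}
For each $Z\in\cB$ there is a unique family of admissible coordinates $w_\vartheta$ at $(Z,\vartheta)$, with constants and neighbourhoods uniform in $\vartheta\in S^1$, such that
\[
w_{\vartheta'}=S_{(\vartheta,\vartheta']}(w_\vartheta),\qquad S_{(\vartheta,\vartheta']}\in G((\vartheta,\vartheta']),
\]
whenever $\vartheta'-\vartheta>0$ is small. The constants are locally uniform in $Z$. Factoring the $S_{(\vartheta,\vartheta']}$ into rays gives an exponentially bounded wall-crossing structure with $a_{-\gamma}=\overline{a_\gamma}$.
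\end{prop}
\begin{proof}
Cover $\{Z\}\times S^1$ by finitely many admissible coordinates. For large $N$, choose one angle $\vartheta_j$ in each interval $[j\pi/N,(j+1)\pi/N)$, and one of these coordinates $w_j$ defined on an arc of fixed width around $\vartheta_j$. By Lemma \ref{transition}, $w_{j+1}=g_j(w_j)$. The charges of $g_j$ have arguments within $\frac\pi2-c$ of $\vartheta_j$, with $c$ independent of $N$. So there are integers $k,l\geq0$ with
\[
g_j\in G((\vartheta_{j-k},\vartheta_{j+1+l}])\quad\text{for all }j,
\]
where these arcs lie within $\frac\pi2-\frac c2$ of $\vartheta_j$.

If $l\geq1$, write $g_j=b_jg_j'$ with $b_j\in G((\vartheta_{j+l},\vartheta_{j+1+l}])$ and $g'_j\in G((\vartheta_{j-k},\vartheta_{j+l}])$. Replace $w_{j+1}$ by $b_j^{-1}(w_{j+1})$. The new transition maps are $g_j'b_{j-1}$, so $l$ has dropped by one. If $k\geq1$, write $g_j=g_j'b_j$, with $b_j\in G((\vartheta_{j-k},\vartheta_{j-k+1}])$ and $g'_j$ supported on the remaining arc. Replace $w_j$ by $b_j(w_j)$. The new maps are $b_{j+1}g_j'$, so $k$ has dropped by one.

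After finitely many steps, $g_j\in G((\vartheta_j,\vartheta_{j+1}])$. For $\vartheta$ in this arc, write $g_j=S_{(\vartheta,\vartheta_{j+1}]}S_{(\vartheta_j,\vartheta]}$ and put $w_\vartheta=S_{(\vartheta_j,\vartheta]}(w_j)$. The same initial coordinates serve for all nearby $Z$, so Lemma \ref{factor} gives the uniformity.

For uniqueness, let $w'_\vartheta$ be a second family. On a fine subdivision, write $w'_{\vartheta_j}=b_j(w_{\vartheta_j})$. Then $b_{j+1}=S'_jb_jS_j^{-1}$, with $S_j,S'_j\in G((\vartheta_j,\vartheta_{j+1}])$. Suppose that some $b_j\neq\id$. Among the pairs $(j,\gamma)$ with $\gamma$ occurring in $\log b_j$, choose one which minimizes $\gamma(h_{\vartheta_j})$. Modulo charges on which $h_{\vartheta_j}$ is larger, $b_j$ is central. If $\arg Z_\gamma\leq\vartheta_j$, then $\gamma$ does not occur in $\log(S'_jS_j^{-1})$, so it occurs in $\log b_{j+1}$. But $\gamma(h_{\vartheta_{j+1}})<\gamma(h_{\vartheta_j})$, a contradiction. If $\arg Z_\gamma>\vartheta_j$, the same argument applies to $b_{j-1}$.

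By uniqueness, the numbers $a_\gamma$ are independent of all choices, and they are defined on the whole of $\widetilde B_0$. Property (W1) holds by construction. For (W2), choose the $\vartheta_j$ to include the endpoints of $J$ and to avoid every $\arg Z_\gamma(u_0)$. In the procedure above, a given Fourier coefficient depends on $Z$ only through the arcs that contain the arguments of finitely many charges. So it is locally constant. For generic $u$, the factor of the ray $\vartheta$ is
\begin{equation}\label{ray}
w\mapsto w+\frac i{2\pi}\sum_{\arg Z_\gamma(u)=\vartheta}a_\gamma(u)e^{2\pi i\gamma(w)}\partial\gamma ,
\end{equation}
and two applications of Lemma \ref{factor} give the exponential bound. Finally, $\varpi$ and $\wsf$ are invariant under $\zeta\mapsto-1/\bar\zeta$ followed by complex conjugation. By uniqueness, $w_{\vartheta+\pi}(\zeta)=\overline{w_\vartheta(-1/\bar\zeta)}$, which gives $a_{-\gamma}=\overline{a_\gamma}$.
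\end{proof}

\subsection{Proof of the Main Theorem}
We return to the fixed manifold $(X,\Omega)$ and restore the parameter $R$.

\begin{thm}\label{main}
There is an exponentially bounded wall-crossing structure $a_\gamma(u)$ on $\widetilde B_0$ with the following property. For each compact $K\subseteq\widetilde B_0$ there are $R_K,r_K>0$ such that, for every generic $u\in K$ and every K\"ahler class on $X$ with $R\geq R_K$, the Ricci-flat form $\omega$ satisfies
\[
\omega+\frac{iR}2\big(\zeta^{-1}\Omega+\zeta\bar\Omega\big)=w(\cdot,\zeta)^*E,\qquad\zeta\in\C^*,
\]
over the ball of radius $r_K$ around $u$. Here $w$ is the solution of \eqref{GMN} obtained by iteration from $\wsf$.
\end{thm}

\begin{proof}
Take the structure of Proposition \ref{stokes}, and let $w_\vartheta$ be the coordinates attached to $Z(u)$. If $[\Omega]\in\cD^\circ$, we restrict them to the given metric. Otherwise we approximate the given metric smoothly by members of $\cM$, which is possible because the K\"ahler condition is open. The finitely many functions $w_j$ are holomorphic and locally bounded on the twistor spaces, so a subsequence converges smoothly. The other $w_\vartheta$ are obtained from them by fixed maps.

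In both cases we obtain functions $w_\vartheta(p,\zeta)$, for $p$ over a ball of fixed radius and $\zeta$ in a sector of fixed width around $\vartheta$. They are holomorphic on the twistor space. They satisfy (a), (c), \eqref{darboux} and the relations of Proposition \ref{stokes}. It remains to show that $w(\zeta):=w_{\arg\zeta}(\zeta)$ solves \eqref{GMN}. By (a) and Cauchy's estimates, $w-\wsf$ lies in the unit ball of $\cH$, so $w$ will be the solution of Lemma \ref{contraction}.

Put $\cX_\gamma=\exp(2\pi i\gamma(w_\vartheta))$ with $\vartheta=\arg Z_\gamma(u)$. When $a_\gamma(u)\neq0$, this function is bounded by $\exp(-cR\|\gamma\|(|\zeta|+|\zeta|^{-1}))$ in a sector of fixed width around its ray. The map \eqref{ray} fixes $\gamma(w)$ for the charges on its ray. Telescoping therefore gives
\begin{equation}\label{jump}
w_{\vartheta'}-w_\vartheta=\frac i{2\pi}\sum_{\arg Z_\gamma(u)\in(\vartheta,\vartheta']}a_\gamma(u)\,\cX_\gamma\,\partial\gamma .
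\end{equation}
This holds first for formal series in $w_\vartheta$. It then holds for functions, since both sides converge absolutely in the norm $\|\cdot\|_t$.

Consider the sum of integrals in \eqref{GMN}, with its factor $1/4\pi^2$ and with densities $\cX_\gamma$. By rotating the contours, continue it analytically from the ray $\arg\zeta=\vartheta$ to a bounded function $I_\vartheta$ on a sector around that ray. By the residue theorem, $I_{\vartheta'}-I_\vartheta$ is the right side of \eqref{jump}. So the functions $w_\vartheta-\wsf-I_\vartheta$ glue to a bounded holomorphic function on $\C^*$, which is a constant $v(p)$. The function $I_\vartheta$ tends to a vector of $\rH^{1,0}$ as $\zeta\to0$, and to a vector of $\rH^{0,1}$ as $\zeta\to\infty$. In particular, $y=w_\vartheta-\wsf$ has limits $y_0$ and $y_\infty$.

We claim that $y_0\in\rH^{1,0}$. As $\zeta\to0$, the harmonic functions $\zeta w_\vartheta$ converge to $\frac{iR}2Z$ uniformly, hence with their derivatives. By (a), the derivatives of $y$ along the fibres also converge. Multiply \eqref{darboux} by $\zeta$, evaluate it on an arbitrary vector $\xi$ and a vertical vector $z$, and let $\zeta\to0$. We obtain
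\[
\Omega(\xi,z)=E\big(dZ(\xi),z+\partial_zy_0\big).
\]
By \eqref{dZ}, $\partial_zy_0$ is $E$-orthogonal to the Lagrangian subspace $\rH^{1,0}$, so it lies in $\rH^{1,0}$. Hence on each fibre, $y_0$ is its mean plus a function with values in $\rH^{1,0}$. Then $E(y_0,dy_0)$ is exact, and the condition $\Fl(\id+y_0)=0$ says that the mean is zero. This proves the claim.

In the same way $y_\infty\in\rH^{0,1}$. Thus $v(p)\in\rH^{1,0}\cap\rH^{0,1}=0$, and $w$ solves \eqref{GMN}. All constants are uniform in $\theta$ and locally uniform in $u$, so $R_K$ and $r_K$ exist.
\end{proof}

\begin{rmk}
Proposition \ref{stokes} and the proof of (W2) are valid on all of $\cB$. So the $a_\gamma$ also obey the wall-crossing formula when the fibration is deformed, and they do not change under the deformations of Theorem \ref{facts} (2).
\end{rmk}

\section{The Instanton Corrections}\label{sec:corr}

Let $\omega^{\mathrm{sf}}$ be the $\zeta$-independent term of $(\wsf)^*E$. This is the semi-flat form of the given K\"ahler class. We write $K_0$ for the modified Bessel function.

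\begin{thm}\label{second}
Let $u$ be generic.
\begin{enumerate}
\item The classes $\partial\gamma$ with $a_\gamma(u)\neq0$ span $\rH_1(X_u,\R)$.
\item Let $\mu(u)=\min\{|Z_\gamma(u)|:a_\gamma(u)\neq0\}$. At the points of $X_u$, as $R\to\infty$,
\[
\omega=\omega^{\mathrm{sf}}-\frac{i}{4\pi^3}\,\partial\bar\partial\sum_\gamma a_\gamma(u)K_0(2\pi R|Z_\gamma|)e^{2\pi i\gamma(\theta)}+O\big(R^Ce^{-4\pi R\mu(u)}\big),
\]
where the error is measured in the coordinates $(u,\theta)$.
\item The wall-crossing structure in Theorem \ref{main} is unique.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Otherwise some $z\neq0$ in $V$ is annihilated by all these charges. Translating $p$ by $z$ then translates the solution of \eqref{GMN} by $z$, so it preserves every $\varpi(\zeta)$. This gives a local Killing field. It extends to the simply connected real analytic manifold $X$ by \cite{No}. This is impossible by Bochner's theorem, since $b_1(X)=0$.

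(2) With $y=w-\wsf$, we have
\begin{equation}\label{expand}
w^*E=(\wsf)^*E+d\big(E(y,d\wsf)+\tfrac12E(y,dy)\big).
\end{equation}
Since $E(y_0,dZ)=0$, the polar parts at $\zeta=0$ give $\Omega=E(dZ,d\theta)$. So $\omega-\omega^{\mathrm{sf}}$ equals the last term of \eqref{expand}, which we evaluate at $|\zeta|=1$. It also follows that $E(\gamma^{1,0},d\theta)$ has type $(1,0)$, so it equals $-\partial(\gamma(\theta))$. Writing $F=\gamma(\wsf(\zeta'))$, we find
\[
E\Big(\frac{\zeta'\gamma^{1,0}+\zeta\gamma^{0,1}}{\zeta'-\zeta},\,d\wsf(\zeta)\Big)=-\partial F-\frac{\zeta}{\zeta'-\zeta}\,dF .
\]
The form $e^{2\pi iF}dF$ is closed, and $\int e^{2\pi iF}d\zeta'/\zeta'=2K_0(2\pi R|Z_\gamma|)e^{2\pi i\gamma(\theta)}$. Hence the first iterate $y^{(1)}$ of \eqref{GMN} makes $dE(y^{(1)},d\wsf)$ equal to the displayed $\partial\bar\partial$-term. At the points of $X_u$, the proof of Lemma \ref{contraction} gives $y=O(R^Ce^{-2\pi R\mu(u)})$ and $y-y^{(1)}=O(R^Ce^{-4\pi R\mu(u)})$, together with first derivatives. This proves (2).

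(3) Let $a'$ be a second structure, and enlarge $\Gamma$ so that it serves for both. By (W2), it suffices to compare them on a dense set. We take $u$ generic and such that $\partial\gamma=\partial\gamma'\neq0$ and $|Z_\gamma(u)|=|Z_{\gamma'}(u)|$ together imply $Z_{\gamma-\gamma'}=0$. This again excludes only countably many hypersurfaces.

Restrict \eqref{expand} to $X_u$ and let $\zeta\to0$. We get $\iota^*\omega=E+dE(y_0,dz)$, where $E(y_0,dz)$ is a $(1,0)$-form. So $\omega$ determines the non-constant Fourier modes of $y_0$. Suppose that $a(u)\neq a'(u)$, and let $\mu$ be the least $|Z_\gamma(u)|$ for which they differ. By the contraction property, the two solutions differ by the first iterate formed with $a-a'$, up to $O(e^{-(2\pi\mu+c)R})$. Adding multiples of $\ell$ to the K\"ahler class keeps $\theta$ fixed and sends $R$ to infinity. It follows that for each $\gamma_0\neq0$ in $\rH_1(X_u,\Q)$,
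\[
\sum_{\partial\gamma=\gamma_0,\ |Z_\gamma(u)|=\mu}\big(a_\gamma(u)-a'_\gamma(u)\big)e^{2\pi i\gamma(\theta)}=0
\]
for all K\"ahler classes. The difference of two charges in this finite sum is a non-zero real linear form on $\ell^\perp/\ell$ that vanishes on $[\Omega]$. So it is non-zero on $(\rH^{1,1}\cap\ell^\perp)/\ell$, and the K\"ahler class can be moved in all these directions. The exponentials are therefore linearly independent, a contradiction.
\end{proof}

\appendix
\section{The proof of Proposition \ref{apriori}}\label{app}

For one degenerating ray of K\"ahler classes, estimates of this kind are due to \cite{To2,GTZ,HT}. We need them uniformly in families, and up to the walls of the K\"ahler cone.

Put $R=|Z|$ and $\tilde\omega=R^{-2}\omega$. Since $\theta$ is bounded, the forms $\Omega_0=R^{-1}\Omega$ lie in a compact smooth family of Lagrangian fibrations on K\"ahler manifolds. After cutting the family into finitely many pieces, we choose smoothly varying K\"ahler forms $\omega_0$. The normalized volume form $dm$ of $\tilde\omega$ is proportional to $(\Omega_0\wedge\bar\Omega_0)^n$, so it is uniformly comparable to $\omega_0^{2n}$. By Lemma \ref{kahler},
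\[
[\tilde\omega]=b\ell+R^{-2}\kappa,
\]
where $C^{-1}\leq b\leq C$ and $\kappa$ is a K\"ahler class in a bounded set. Fujiki's relation gives
\begin{equation}\label{trace}
\int_M\tr_{\tilde\omega}\omega_0\,dm=2n\,\frac{q(\omega_0,\tilde\omega)}{q(\tilde\omega)}\leq CR^2 .
\end{equation}

\emph{Step 1. The diameter.} We argue as in \cite{To1}. The integral of $\tilde\omega\wedge\omega_0^{2n-1}$ is bounded. So the straight segments joining two points of a fixed coordinate ball have bounded average $\tilde\omega$-length. Hence some $\tilde\omega$-ball of bounded radius has $dm$-measure at least $c$. By Bishop--Gromov comparison, centred at a distant point, the diameter is bounded. Therefore $(M,\tilde\omega,dm)$ satisfies a uniform Sobolev inequality, and balls of a fixed radius have measure bounded below.

\emph{Step 2. The base directions.} We show that $\tau=\tr_{\tilde\omega}\pi^*\chi$ is bounded. Choose a form $\kappa_0\leq C\omega_0$ in the class $\kappa$, and a function $v$ with $\kappa_0+i\partial\bar\partial v>0$ and $\sup v=0$. Write
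\[
\tilde\omega=\eta+i\partial\bar\partial\varphi,\qquad\eta=b\pi^*\chi+R^{-2}\kappa_0,\qquad\sup\varphi=0 .
\]
Let $\varphi_\eta$ be the supremum of the non-positive $\eta$-plurisubharmonic functions. The uniform estimate for big classes \cite[\S1]{DGG} states that $\varphi\geq\varphi_\eta-C$. The constant depends only on an exponential integrability bound for $\eta$-plurisubharmonic functions and on an $L^p$ bound for the normalized density. Both are uniform here, since $\eta\leq C\omega_0$. As $\varphi_\eta\geq R^{-2}v$, the function $\psi=\varphi-R^{-2}v$ satisfies
\[
-C\leq\psi\leq-R^{-2}v,\qquad\Delta\psi\leq2n-b\tau ,
\]
where $\Delta=\tr_{\tilde\omega}i\partial\bar\partial$. The Chern--Lu inequality gives $\Delta\log\tau\geq-C\tau$. Apply the maximum principle to $\log\tau-A\psi$, for a large constant $A$. We get $\tau\leq Ce^{-AR^{-2}v}$. By the exponential integrability of $v$, the function $\tau$ is bounded in $L^{4n}(dm)$ for large $R$. Since $\Delta\tau\geq-C\tau^2$, Moser iteration gives $\tau\leq C$.

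\emph{Step 3. The fibre directions.} Let $U\subseteq B_0$ be a small ball around a point of $K$. The universal cover of $\pi^{-1}(U)$ is $U\times\C^n$. Let $z=(z',z'')\in\R^{2n}$ be the flat fibre coordinates, and let $x=z/R$. If $\Pi(u)$ is the period matrix, then $t=x'+\Pi(u)x''$ is a holomorphic fibre coordinate. The form $dx$ descends to $\pi^{-1}(U)$, and $\int|dx|^2dm\leq C$ by \eqref{trace}.

Let $p$ lie over a smaller ball. By Step 2, there is a uniform $r$ such that the metric ball $B_{10r}(p)$ lies in $\pi^{-1}(U)$. Let $\widetilde B_r$ be the ball around a lift of $p$. We use the covering argument of \cite{KW}. Let $N$ be the number of deck transformations which move the lift by at most $2r$. A point has at most $N$ preimages in $\widetilde B_r$, and
\[
N\operatorname{vol}B_r(p)\leq\operatorname{vol}\widetilde B_{3r}\leq3^{4n}\operatorname{vol}\widetilde B_r .
\]
By Step 1, the average of $|dx|^2$ over $\widetilde B_r$ is therefore bounded. Let $x_0$ be the average of $x$. By the Poincar\'e inequality, the holomorphic function
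\[
F=(x'-x_0')+\Pi(u)(x''-x_0'')
\]
has bounded mean square on $\widetilde B_r$. The mean value inequality and the Cheng--Yau gradient estimate bound $F$ and $dF$ at the centre. Since $\im\Pi$ is invertible and $|du|\leq C$, we obtain $|dx|\leq C$ at $p$.

\emph{Step 4. Conclusion.} By Steps 2 and 3, in the coordinates $(u,t)$ with $|t|<1$, the metric $\tilde\omega$ is bounded below by a multiple of the Euclidean metric. Its volume form is a fixed multiple of $R^{-2n}(\Omega_0\wedge\bar\Omega_0)^n$. In these coordinates its density is the squared modulus of a holomorphic function of $u$, bounded above and below. So $\tilde\omega$ is uniformly equivalent to the Euclidean metric. By the local Calabi and Evans--Krylov estimates (see \cite{HT}) and Morrey's analyticity theorem \cite{Mo}, its coefficients extend, with uniform bounds, to a complex neighbourhood of uniform size.

By the Hodge--Riemann relations, a real harmonic $2$-form $\alpha$ satisfies
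\[
\int_M|\alpha|^2dm=c_n\frac{2q(\alpha^+)-q(\alpha)}{q(\tilde\omega)},
\]
where $\alpha^+$ is the projection of $[\alpha]$ to the span of the three K\"ahler classes. If $[\alpha]$ is polynomially bounded, then so is the $L^2$-norm of $\alpha$ on the coordinate ball. By interior analytic estimates, $\alpha$ extends with a polynomial bound to a complex neighbourhood of uniform size. Along the fibre, this neighbourhood contains all complex $z=Rx$ with $|z|<cR$. By periodicity in $z$, the form $\alpha$ is moderate. \qed

\end{document}
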